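\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,fullpage}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ques}[thm]{Question}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Growth of groups with weakly contracting geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated group that contains a weakly contracting quasi-geodesic and is not virtually cyclic. We show that every Cayley graph of $G$ is growth tight and has exponential growth with at most a polynomial correction. The hypothesis is invariant under quasi-isometry, and it holds for every group quasi-isometric to a non-virtually cyclic rank-one CAT(0) group. We also prove that a group whose divergence satisfies $\sum_r 1/\Div(r)<\infty$ is virtually cyclic or has exponential growth. Finally, we construct a group with a weakly contracting element in which torsion elements are exponentially generic in every Cayley graph. Thus weak contraction alone supports a growth theory, as Choi proposed, but it does not imply that Morse elements are generic.

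\noindent{\bf MSC classes:} 20F65, 20F67, 20F69
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Negative curvature in a group can be detected by counting. Let $G$ be a group with a finite symmetric generating set $S$, let $B_S(n)$ be the ball of radius $n$ in the word metric, and let
\[
\lambda_S(G):=\lim_{n\to\infty}\big(\#B_S(n)\big)^{1/n}
\]
be the growth rate. If $G$ is a non-elementary hyperbolic group, three statements hold for every $S$. First, $\lambda_S(G)>1$. Second, $G$ is \emph{growth tight} \cite{GH97}: every quotient by an infinite normal subgroup has a strictly smaller growth rate with respect to the image of $S$ \cite{AL02}. Third, Morse elements are \emph{generic}: their proportion in $B_S(n)$ tends to $1$ \cite{GTT18}.

These statements are now known for all finitely generated acylindrically hyperbolic groups. I.~Choi proved genericity for mapping class groups \cite{Cho25a} and then in general \cite{Cho25b}. L.~Ding and W.~Yang proved exponential genericity and growth tightness \cite{DY26b}. Their proofs use an action on an auxiliary space, and a quasi-isometry between groups need not transport such an action.

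A quasi-isometry does transport the \emph{weak contraction} property of Masur and Minsky \cite{MM99}. A quasi-geodesic $\gamma$ has this property if there is a coarse retraction onto $\gamma$ under which a ball has uniformly bounded image whenever its radius is a small fixed fraction of its distance to $\gamma$ (Definition~\ref{dfn:weak}). In \cite[Section 1.1]{Cho25a}, Choi names as his ultimate goal a growth theory that uses only this property of the word metric, with genericity as the expected outcome. The three statements above make this goal concrete.

\begin{ques}\label{q:main}
Let $G$ be a finitely generated group that is not virtually cyclic and contains a weakly contracting quasi-geodesic.
\begin{enumerate}
\item[(a)] Does $G$ have exponential growth?
\item[(b)] Is $G$ growth tight for every finite generating set?
\item[(c)] If the quasi-geodesic is the axis of an element, are Morse elements generic?
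\end{enumerate}
\end{ques}

We answer all three parts. The answers to (a) and (b) are affirmative.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group that is not virtually cyclic and contains a weakly contracting quasi-geodesic. Let $S$ be any finite symmetric generating set and let $\lambda=\lambda_S(G)$. Then $\lambda>1$ and the following hold.
\begin{enumerate}
\item There is $C>0$ such that $\lambda^n\le \#B_S(n)\le (n+1)^C\lambda^n$ for all $n\ge0$.
\item For every infinite normal subgroup $N$, we have $\lambda_S(G/N)<\lambda$.
\item For every infinite normal subgroup $N$, we have $\limsup_n \#\big(N\cap B_S(n)\big)^{1/n}>\sqrt{\lambda}$.
\end{enumerate}
\end{theorem}

Item (2) comes from a criterion that mentions only divergence and volume growth; see Theorem~\ref{thm:tight}. Since the hypothesis of Theorem~\ref{thm:main} is invariant under quasi-isometry, we obtain:

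\begin{theorem}\label{thm:CAT0}
The conclusions of Theorem~\ref{thm:main} hold for every finitely generated group that is not virtually cyclic and is quasi-isometric to a rank-one CAT(0) group, or to a hierarchically hyperbolic group with a Morse element.
\end{theorem}

Exponential growth requires much less than weak contraction. Let $\Div(r)$ be the length needed to join any two points of the sphere of radius $r$ outside the ball of radius $r/10$ (Definition~\ref{dfn:div}). The next theorem relates divergence to volume growth in an arbitrary finitely generated group.

\begin{theorem}\label{thm:div}
Let $G$ be a finitely generated group that is not virtually cyclic.
\begin{enumerate}
\item If $\sum_{r\ge1}1/\Div(r)<\infty$, then $G$ has exponential growth.
\item If $\Div(r)/r\to\infty$, then $\#B_S(n)\ge\exp(n^{1-o(1)})$. This applies whenever all asymptotic cones of $G$ have cut points, and in particular whenever $G$ contains a Morse geodesic.
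\end{enumerate}
\end{theorem}

For example, divergence at least $r(\log r)^{1+\epsilon}$ forces exponential growth. By (2), a group of intermediate growth at most $\exp(n^{\alpha})$, with $\alpha<1$, has no Morse geodesic.

The answer to Question~\ref{q:main}(c) is negative, for every generating set at once.

\begin{theorem}\label{thm:counter}
There is a $2$-generated group $G$, not virtually cyclic, with a weakly contracting element $t$ such that every element of infinite order is conjugate to a power of $t$. For every finite symmetric generating set $S$, we have $\lambda_S(G)>1$ and
\[
\frac{\#\{g\in B_S(n): g\text{ has infinite order}\}}{\#B_S(n)}\le\lambda_S(G)^{-n/2+o(n)}.
\]
In particular, torsion elements are exponentially generic in every Cayley graph of $G$.
\end{theorem}

By \cite{Cho25b}, this group is not acylindrically hyperbolic, although Theorem~\ref{thm:main} applies to it.

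We leave three problems open. We do not remove the polynomial factor in Theorem~\ref{thm:main}(1). We do not decide whether Morse elements are generic in every group quasi-isometric to a rank-one CAT(0) group. We also do not know whether the summability in Theorem~\ref{thm:div}(1) can be weakened to $\Div(r)/r\to\infty$.

\subsection{Context and related results}

Growth tightness was extended from hyperbolic groups to actions with a strongly contracting element by Yang \cite{Yan14} and by Arzhantseva, Cashen and Tao \cite{ACT15}. Strong contraction depends on the metric, so these results do not cover all word metrics. The closest result to Theorem~\ref{thm:main} is that of Ding and Yang, who prove items (2) and (3) for acylindrically hyperbolic groups using projection complexes \cite{DY26a,DY26b}. Their hypothesis does not assume weak contraction, and ours does not assume an action. For mapping class groups both hypotheses hold, and our argument gives a new and short proof of their growth tightness theorem.

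Goldsborough, Hagen, Petyt and Sisto transport hyperbolic actions through quasi-isometries for a class of well-behaved hierarchically hyperbolic groups \cite{GHPS}. This underlies the quasi-isometry invariant part of \cite{Cho25a}. We know of no such theorem for CAT(0) groups; compare \cite[Question A.29]{DSZ25}. Theorem~\ref{thm:CAT0} does not need one.

A Morse element is known to give exponential growth when it lies in a suitable free subgroup, as in Morse local-to-global groups \cite{RST22}. Without such structure, the question was left aside: Chawla, Choi, He and Rafi assume exponential growth separately in their central limit theorem for groups with a superlinear-divergent quasi-geodesic \cite{CCHR}. Theorem~\ref{thm:main} shows that this assumption excludes only virtually cyclic groups. The link between divergence and cut points is due to Dru\c{t}u, Mozes and Sapir \cite{DMS10}.

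Groups with Morse elements that are not acylindrically hyperbolic appear in \cite{OOS09} and \cite{AZ26}. The group of Theorem~\ref{thm:counter} is a direct limit of hyperbolic groups, in the tradition of \cite{Ols93,OOS09}. The additional task is to keep the contraction constant of $t$ fixed along the sequence.

\subsection{Strategy}

The usual proof of growth tightness takes a geodesic word of length $L$ in $G/N$ and inserts elements of $N$ at $m$ places \cite{AL02,Yan14,ACT15}. Choi's letter replacement in \cite{Cho25a} is of the same kind. If the places can be read off from the result, each insertion multiplies the count by about $L$ and costs only a bounded amount of length.

A weakly contracting segment of length $r$ controls geodesics only up to length $e^{cr}$. This logarithmic loss is familiar from \cite{CCHR,Cho25a}. An insertion that is visible at scale $L$ therefore has length about $c^{-1}\log L$, which costs a factor $L^{(\log\lambda)/c}$. We have no control over $c$, so the cost may exceed the gain.

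We therefore do not ask that insertions be visible at scale $L$. We cut the word into blocks whose length is a large multiple of $\log L$, and use insertions that are visible only within one block. Two choices of places may now give the same element. However, if they first differ at the block $z$, where $\sigma$ is inserted, the coincidence has the form
\[
z^{-1}\sigma z=\text{an element determined by the later blocks}.
\]
This equation has few solutions $z$. Hence most words admit no coincidence at all, and we gain a factor $L^{m/2}$ for any fixed $m$. Such a gain does not by itself change a growth rate, but it contradicts the polynomial bound in Theorem~\ref{thm:main}(1).

That bound and Theorem~\ref{thm:div} follow from an inequality saying that ball sizes are nearly supermultiplicative. Inequalities of this type usually rest on an extension lemma for independent contracting elements \cite{Yan19}. We may have no such elements, so we find the connecting words by comparing the volumes of two balls.

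\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:tight}, $G$ is an infinite group with a fixed finite symmetric generating set $S$. We write $d$ for the left-invariant word metric and $|g|=d(1,g)$. For real $r\ge0$, let $B(g,r)$ be the closed ball about $g$, and put
\[
B(r):=B(1,r),\qquad V(r):=\#B(r),\qquad \lambda:=\lambda_S(G).
\]
By submultiplicativity, $V(n)\ge\lambda^n$ and $V(n)=\lambda^{n+o(n)}$ for integers $n$.

Paths are edge paths in the Cayley graph. A path \emph{avoids} a set if none of its vertices lies in that set. For each $g$ we fix a geodesic $[1,g]$, and we put $[g,h]:=g[1,g^{-1}h]$.

\begin{dfn}\label{dfn:weak}
Let $X$ be a geodesic metric space and let $I$ be $\Z_{\ge0}$ or $\Z$. A quasi-geodesic $\gamma:I\to X$ is \emph{weakly contracting} if there are $K\ge1$ and $p:X\to\R$ such that:
\begin{enumerate}
\item $|p(\gamma(i))-i|\le K$ for all $i\in I$;
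\item $|p(x)-p(y)|\le K$ whenever $d(x,y)\le1+d(x,\gamma)/K$.
\end{enumerate}
An element $t\in G$ is \emph{weakly contracting} if $n\mapsto t^n$ is a weakly contracting quasi-geodesic.
\end{dfn}

This is the contraction property of \cite{MM99}, with the retraction recorded by its parameter along $\gamma$. It implies that $\gamma$ is Morse. In a Cayley graph it suffices to define $p$ on vertices.

\begin{lem}\label{lem:QI}
The existence of a weakly contracting quasi-geodesic is invariant under quasi-isometries of geodesic spaces.
\end{lem}

\begin{proof}
Let $\phi:Y\to X$ be a quasi-isometry, and let $\gamma$, $p$, $K$ be as above in $X$. Let $\gamma'$ be the image of $\gamma$ under a quasi-inverse. For suitable $K'$ and $C$, the inequality $d(x,y)\le1+d(x,\gamma')/K'$ implies $d(\phi x,\phi y)\le C+d(\phi x,\gamma)/K$. We can then pass from $\phi x$ to $\phi y$ by one step of length at most $d(\phi x,\gamma)/K$ and at most $C+1$ steps of length at most $1$. Hence $p\circ\phi$ satisfies (2) with a larger constant. Condition (1) follows because (2) makes $p$ coarsely Lipschitz.
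\end{proof}

\begin{dfn}\label{dfn:div}
For an integer $r\ge1$, let $\Div(r)\in[0,\infty]$ be the maximum, over all $x,y$ with $|x|=|y|=r$, of the least length of a path from $x$ to $y$ that avoids $B(r/10)$. Define $\Div^*(r)$ in the same way, allowing only paths that are concatenations of at most $12$ geodesics.
\end{dfn}

Clearly $\Div^*\ge\Div$. The function $\Div$ is Gersten's divergence; see \cite[Section 3]{DMS10} for its equivalence with other definitions. We need the following consequence of known theorems.

\begin{fact}\label{fact:doubling}
If $G$ is not virtually cyclic and $\Div(r)/r$ is unbounded, then $V(2r)/V(r)\to\infty$ as $r\to\infty$.
\end{fact}

Indeed, if $V(2r)/V(r)$ is bounded along a sequence $r\to\infty$, then $G$ is virtually nilpotent by Breuillard, Green and Tao \cite[Corollary 11.2]{BGT12}. A group that satisfies a law and is not virtually cyclic has no cut points in its asymptotic cones \cite[Section 6]{DS05}. It therefore has linear divergence \cite[Lemma 3.17]{DMS10}.

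\begin{lem}\label{lem:cones}
If every asymptotic cone of $G$ has a cut point, then $\Div(r)/r\to\infty$.
\end{lem}

\begin{proof}
Suppose that $\Div(r_i)\le Cr_i$ with $r_i\to\infty$, and take a cone with scaling sequence $(r_i)$. By homogeneity, its basepoint $o$ is a cut point. Every point of the cone lies on a bi-infinite geodesic, so every component of the complement of $o$ is unbounded. Choose points $\lim x_i$ and $\lim y_i$ in different components, each at distance $2$ from $o$. The vertices of $[1,x_i]$ and $[1,y_i]$ at distance $r_i$ from $1$ converge to points of the same two components. They are joined by paths of length at most $Cr_i$ avoiding $B(r_i/10)$. The limit path avoids $o$, a contradiction.
\end{proof}

A Morse geodesic gives cut points in every asymptotic cone \cite[Proposition 3.24]{DMS10}. The next proposition is the only place where weak contraction enters the proof of Theorem~\ref{thm:main}.

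\begin{prop}\label{prop:weakDiv}
If $G$ contains a weakly contracting quasi-geodesic, then there is $c>0$ such that $\Div(r)\ge cr^2$ and $\Div^*(r)\ge e^{cr}$ for all large $r$.
\end{prop}

\begin{proof}
Let $\gamma$, $p$, $K$ be as in Definition~\ref{dfn:weak}. After interpolating $\gamma$, rescaling $p$ and enlarging $K$, we may assume that $d(\gamma(j),\gamma(j+1))\le1$ for all $j$. Note that $p$ is $K$-Lipschitz on $G$.

Let $r\ge80K$. Choose $i_-<i<i_+$ such that $x=\gamma(i_-)$ and $y=\gamma(i_+)$ are at distance $r$ from $\gamma(i)$. Then $|i_\pm-i|\ge r$. Translating, we may assume that $\gamma(i)=1$. If $\gamma(j)$ is a closest point of $\gamma$ to $g\in G$, then $|p(g)-j|\le Kd(g,\gamma)+K$. Hence
\[
|g|\le d(g,\gamma)+|j-i|\le 2Kd(g,\gamma)+|p(g)-i|+K.
\]
Put $J=[i-r/40,\,i+r/40]$. It follows that
\begin{equation}\label{eqn:far}
|g|>r/10\ \text{ and }\ \operatorname{dist}(p(g),J)\le K\quad\Longrightarrow\quad d(g,\gamma)\ge |g|/(4K).
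\end{equation}
Let $q(g)$ be the point of $J$ closest to $p(g)$. Then $q(y)-q(x)=r/20$.

Put $a=1/(4K^2)$. Call a path $\beta$ \emph{short} if it avoids $B(r/10)$ and has length at most $1+a\min_{g\in\beta}|g|$. We claim that $q$ varies by at most $2K$ on a short path. If $q$ is not constant on $\beta$, some vertex $g\in\beta$ has $p(g)$ within $K$ of $J$. By \eqref{eqn:far}, all of $\beta$ lies within $1+d(g,\gamma)/K$ of $g$, and the claim follows from weak contraction. Thus a path from $x$ to $y$ cannot be cut into fewer than $r/(40K)$ short paths.

A path of length $\ell$ avoiding $B(r/10)$ can be cut into at most $1+10\ell/(ar)$ short paths. This gives the bound for $\Div$.

Now consider a geodesic of length at most $\ell$ avoiding $B(r/10)$, and let $g_0$ be one of its vertices closest to $1$. Each of its vertices $g$ satisfies $d(g_0,g)\le2|g|$. Cut the geodesic on both sides of $g_0$ at the distances $t_0=0$ and $t_{k+1}=t_k+1+\lfloor at_k/2\rfloor$. The pieces are short. Since $t_{k+1}\ge(1+a/2)t_k$, there are at most $C\log(\ell+2)$ of them, where $C$ depends only on $K$. Hence a concatenation of at most $12$ geodesics from $x$ to $y$, of length $\ell$ and avoiding $B(r/10)$, satisfies $12C\log(\ell+2)\ge r/(40K)$. This gives the bound for $\Div^*$.
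\end{proof}

\section{Linking geodesics across a ball}\label{sec:link}

In this section, $G$ is not virtually cyclic and $\Div(r)/r$ is unbounded. Using Fact~\ref{fact:doubling}, we fix $r_0\ge110$ such that
\[
V(r/2)\ge224\,V(r/5)\qquad\text{for all }r\ge r_0.
\]
For integers $r\ge r_0$ we have $\lfloor r/10\rfloor\ge r/11$. Our first lemma shows that most translates of a geodesic miss a given ball.

\begin{lem}\label{lem:steer}
Let $r\ge r_0$, and let $x,o,z\in G$ with $|x|=r$ and $|o|\le3r$. Then $s[1,z]$ avoids $B(o,r/10)$ for at least three quarters of the elements $s\in B(x,r/2)$.
\end{lem}

\begin{proof}
Let $z_i$ be the vertex of $[1,z]$ with $|z_i|=i$. If $sz_i\in B(o,r/10)$, then $i\le|s|+|o|+r/10<5r$. Let $j$ be the largest multiple of $\lfloor r/10\rfloor$ with $j\le i$. Then $sz_j\in B(o,r/5)$, that is, $s\in B(o,r/5)z_j^{-1}$. There are at most $56$ possible values of $j$. So the number of exceptional $s$ is at most $56V(r/5)\le V(r/2)/4$.
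\end{proof}

\begin{prop}\label{prop:product}
Let $n\ge r\ge r_0$ be integers with $\Div^*(r)>8n$. Then
\[
V(n)^2\le224\,\frac nr\,V(r/5)\,V(2n+3r).
\]
\end{prop}

\begin{proof}
Let $x,y$ realize $\Div^*(r)$. Apply Lemma~\ref{lem:steer} with $o=1$ and average over $z\in B(n)$. We obtain $s'\in B(x,r/2)$, $s\in B(y,r/2)$ and sets $Z',Z\subseteq B(n)$, each of size at least $V(n)/2$, such that $s'[1,z']$ and $s[1,z]$ avoid $B(r/10)$ for all $z'\in Z'$ and $z\in Z$.

For such a pair put $g=(s'z')^{-1}sz\in B(2n+3r)$. Consider the path
\[
x\to s'\to s'z'\to sz\to s\to y
\]
whose sides are $[x,s']$, $s'[1,z']$, $s'z'[1,g]$, the reverse of $s[1,z]$, and $[s,y]$. Its length is at most $4n+4r\le8n$, so it meets $B(r/10)$. Only the middle side can do so. Hence $(s'z')^{-1}$ lies within $r/10$ of $[1,g]$.

Since $|g|\le5n$, the $r/10$-neighborhood of $[1,g]$ is covered by at most $56n/r$ balls of radius $r/5$. Moreover, $g$ and $z'$ determine $z$. So the map $(z',z)\mapsto g$ is at most $56(n/r)V(r/5)$-to-one, and the inequality follows.
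\end{proof}

We next show that the connecting element can be taken in a prescribed normal subgroup.

\begin{prop}\label{prop:normal}
Let $r\ge r_0$, let $\nu\in G$ satisfy $2r\le|\nu|\le3r$, and let $R\ge0$ satisfy $\Div^*(r)>12R+16r$. For all $z,z'\in B(R)$ there is $\sigma\in B(6r)$, either trivial or conjugate to $\nu$, such that $(z')^{-1}$ lies within $2r$ of the geodesic $[1,(z')^{-1}\sigma z]$.
\end{prop}

\begin{proof}
Let $x_1,x_2$ realize $\Div^*(r)$. Apply Lemma~\ref{lem:steer} with $o=1$ and with $o=\nu^{-1}$. For $j=1,2$ we obtain $s_j\in B(x_j,r/2)$ such that both $s_j[1,z]$ and $\nu s_j[1,z]$ avoid $B(r/10)$. Put $\sigma_j=s_j^{-1}\nu s_j\in B(6r)$. Let $\alpha_j$ be the path
\[
x_j\to s_j\to s_jz\to s_jz'\to \nu s_jz\to\nu s_j\to\nu
\]
whose six sides, up to orientation, are
\[
[x_j,s_j],\quad s_j[1,z],\quad s_j[z',z],\quad s_j[z',\sigma_jz],\quad \nu s_j[1,z],\quad \nu[1,s_j].
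\]
Its length is at most $r/2+R+2R+(2R+6r)+R+3r/2=6R+8r$.

The paths $\alpha_1$ and $\alpha_2$ together join $x_1$ to $x_2$ by $12$ geodesics of total length less than $\Div^*(r)$. So some $\alpha_j$ meets $B(r/10)$. Its first and last sides stay at distance at least $r/2$ from $1$. Its second and fifth sides avoid $B(r/10)$ by the choice of $s_j$. Hence $s_j[z',\sigma z]$ meets $B(r/10)$ for some $\sigma\in\{1,\sigma_j\}$.

As $|s_j|\le3r/2$, the geodesic $[z',\sigma z]=z'[1,(z')^{-1}\sigma z]$ meets $B(2r)$. Translating by $(z')^{-1}$ gives the claim.
\end{proof}

\section{Divergence and growth}\label{sec:growth}

Put $f=\log V$. Proposition~\ref{prop:product} says that the excess $f(n)-f(r/5)$ nearly doubles when $n$ does. We iterate this, increasing $r$ only when we must.

\begin{proof}[Proof of Theorem~\ref{thm:div}]
The last sentence of (2) follows from Lemma~\ref{lem:cones}. For each $j\ge0$, choose an integer $r_j\in[2^j,2^{j+1})$ at which $\Div$ is largest, and put $M_j=\Div(r_j)/2^j\in(0,\infty]$. In case (1),
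\[
\sum_j1/M_j\le\sum_r1/\Div(r)<\infty.
\]
In both cases $M_j\to\infty$, so the results of Section~\ref{sec:link} apply.

Fix a large $j_0$ and put $n_0=r_{j_0}$. Given $n_k$, let $j(k)$ be the least $j\ge j_0$ with $\Div(r_j)>8n_k$, and put
\[
\rho_k=r_{j(k)},\qquad n_{k+1}=2n_k+3\rho_k,\qquad u_k=f(n_k)-f(n_0/5).
\]
Let $\epsilon_k=0$ if $j(k)=j_0$, and let $\epsilon_k=\rho_k/n_k$ otherwise. In the latter case $8n_k\ge\Div(r_{j(k)-1})$, so $\epsilon_k\le32/M_{j(k)-1}$. Since $n_k$ at least doubles at each step, we have $\sum_{k:\,j(k)=j}\epsilon_k\le64/M_{j-1}$ for $j>j_0$.

Using also Fact~\ref{fact:doubling}, we choose $j_0$ so large that
\[
n_0\ge r_0,\qquad u_0\ge48,\qquad \sup_k\epsilon_k\le10^{-3},\qquad\text{and in case (1),}\quad\sum_k\epsilon_k\le10^{-3}.
\]
Then $n_0\le\rho_k\le n_k$ and $2\le n_{k+1}/n_k\le5$. Moreover $\rho_k/n_k\to0$, whether $j(k)$ is bounded or not.

Proposition~\ref{prop:product} and the bound $n_k/\rho_k\le5^k$ give
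\begin{equation}\label{eqn:rec}
u_{k+1}\ge2u_k-e_k-6(k+1),\qquad\text{where }e_k:=f(\rho_k/5)-f(n_0/5).
\end{equation}
If $j(k)=j_0$, then $e_k=0$. Otherwise, let $i$ be the least index with $\rho_k\le n_i$. Then $1\le i\le k$ and $n_i\le5n_{i-1}<5\rho_k$, so
\begin{equation}\label{eqn:back}
e_k\le u_i,\qquad n_i/n_k\le5\epsilon_k.
\end{equation}

\emph{Case (1).} We have $\sum_k\rho_k/n_k\le2+\sum_k\epsilon_k\le3$. Hence
\[
n_k/n_l\le e^{9/2}\,2^{k-l}\le100\cdot2^{k-l}\qquad(l\le k).
\]
In the situation of \eqref{eqn:back}, this yields $2^{i-k}\le500\epsilon_k$. Put $v_k=u_k/2^k$ and $W_k=\max_{l\le k}v_l$. Then \eqref{eqn:rec} gives
\[
v_{k+1}\ge v_k-250\,\epsilon_kW_k-3(k+1)2^{-k}.
\]
Fix $k$, and sum these inequalities starting from an index $l\le k$ with $v_l=W_k$. Since $W_k\ge u_0\ge48$, we get
\[
v_k\ge W_k-W_k/4-12\ge24.
\]
Thus $f(n_k)\ge24\cdot2^k$ while $n_k\le100\cdot2^kn_0$. So $\lambda>1$.

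\emph{Case (2).} We prove by induction that $u_{k+1}\ge\frac32u_k$. Assume this for all smaller indices. In the situation of \eqref{eqn:back}, we have $5^{i-k}\le5\epsilon_k$. As $(3/2)^4\ge5$, it follows that
\[
e_k\le(2/3)^{k-i}u_k\le(5\epsilon_k)^{1/4}u_k.
\]
Also $u_k\ge48(3/2)^k$. So \eqref{eqn:rec} gives
\[
\frac{u_{k+1}}{u_k}\ge2-(5\epsilon_k)^{1/4}-\frac{k+1}{8}\Big(\frac23\Big)^k\ge2-\frac13-\frac16.
\]
This completes the induction. The middle expression tends to $2$, and so does $n_{k+1}/n_k$. Hence $\liminf_k(\log u_k)/(\log n_k)\ge1$. Since $f$ is nondecreasing and $n_{k+1}\le5n_k$, we conclude that $f(n)\ge n^{1-o(1)}$.
\end{proof}

\begin{cor}\label{cor:poly}
Under the hypotheses of Theorem~\ref{thm:main}, we have $\lambda>1$, and there is $C$ such that $V(n)\le(n+1)^C\lambda^n$ for all $n\ge0$.
\end{cor}

\begin{proof}
Proposition~\ref{prop:weakDiv} and Theorem~\ref{thm:div}(1) give $\lambda>1$. For large $n$, apply Proposition~\ref{prop:product} with $r=\lceil c^{-1}\log(9n)\rceil$. Since $V(2n+3r)\le V(2n)V(3r)$ and $f(3r)=O(\log n)$, there is $C'$ such that
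\[
f(2n)\ge2f(n)-C'\log n\qquad(n\ge2).
\]
Apply this to $2^kn$, divide by $2^{k+1}$, and sum over $k\ge0$. We obtain $n\log\lambda\ge f(n)-C'\log(2n)$ for $n\ge2$, which implies the claim.
\end{proof}

\section{Growth tightness}\label{sec:tight}

We now prove the criterion announced in the introduction.

\begin{thm}\label{thm:tight}
Suppose that $G$ is not virtually cyclic, that $\Div(r)/r\to\infty$, and that $V(n)\le(n+1)^C\lambda^n$ for some integer $C\ge1$ and all $n$. Then $\lambda_S(G/N)<\lambda$ for every infinite normal subgroup $N$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:div}(2), $V$ is not polynomially bounded, so $\lambda>1$. Put $Q=G/N$, and suppose that $\lambda_S(Q)=\lambda$.

Since $N$ is infinite, there are arbitrarily large integers $r$ for which $N$ contains an element $\nu$ with $2r\le|\nu|\le3r$. We let $r$ tend to infinity through such values, and put
\[
m=2C+1,\qquad A=24(m+C)+3,\qquad R=Ar,\qquad M=\lceil\lambda^{12r}\rceil,\qquad L=MR.
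\]
Note that $M$ and $L$ are both $\lambda^{12r+o(r)}$.

\emph{The insertions.} For large $r$ we have $\Div^*(r)>12R+16r$. For each $z\in B(R)$, Proposition~\ref{prop:normal} with $z'=z$ gives $\sigma(z)\in N\cap B(6r)$ such that $z^{-1}$ lies within $2r$ of $[1,\Phi(z)]$, where
\[
\Phi(z):=z^{-1}\sigma(z)z.
\]
Therefore every fiber of $\Phi:B(R)\to G$ has size at most
\begin{equation}\label{eqn:fiber}
T:=(2R+6r+1)V(2r)=\lambda^{2r+o(r)}.
\end{equation}

\emph{The words.} Order $S$, and represent each element of $Q$ by its lexicographically least shortest word over $S$. Let $\mathcal W_k$ be the set of such words of length $k$. Subwords of these words are again of this kind. Hence $\#\mathcal W_k$ is submultiplicative, and
\[
\lambda^k\le\#\mathcal W_k\le V(k)\le(k+1)^C\lambda^k.
\]
Cut each $w\in\mathcal W_L$ into $M$ blocks of length $R$, and let $z_1,\dots,z_M\in B(R)$ be their values in $G$. For an $m$-element set $I\subseteq\{1,\dots,M\}$, define
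\[
w_I:=\sigma_1z_1\cdots\sigma_Mz_M\in B(L+6mr),\qquad
\sigma_i:=\begin{cases}\sigma(z_i)&\text{if }i\in I,\\ 1&\text{otherwise.}\end{cases}
\]
The elements $w_I$ and $w$ have the same image in $Q$, so $w_I$ determines $w$.

\emph{Coincidences are rare.} Fix two such sets $I\ne J$. Let $i$ be the least element of their symmetric difference, and assume by symmetry that $i\in I$. Suppose that $w_I=w_J$. Cancelling the common prefix gives
\[
\sigma(z_i)z_i\,b_I=z_i\,b_J,
\]
where $b_I$ and $b_J$ depend only on $I$, $J$ and $z_{i+1},\dots,z_M$. Thus $\Phi(z_i)=b_Jb_I^{-1}$.

So once the part of $w$ after the $i$-th block is given, there are at most $T$ possibilities for $z_i$. The word $w$ is determined by $z_i$ and its parts before and after the $i$-th block. Hence the number of $w\in\mathcal W_L$ with $w_I=w_J$ is at most
\[
\#\mathcal W_{(i-1)R}\cdot T\cdot\#\mathcal W_{(M-i)R}\le(L+1)^{2C}\,T\,\lambda^{L-R}.
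\]
There are at most $M^{2m}$ pairs $(I,J)$. By \eqref{eqn:fiber}, the number of words with some coincidence is at most
\[
\lambda^{L+(24m+24C+2-A)r+o(r)}=\lambda^{L-r+o(r)}.
\]
For large $r$, this is less than half of $\#\mathcal W_L$.

\emph{Conclusion.} Each remaining word contributes $\binom Mm$ distinct elements of $B(L+6mr)$, and different words contribute to different cosets of $N$. Therefore
\[
\tfrac12\lambda^L\binom Mm\le V(L+6mr)\le(L+6mr+1)^C\lambda^{L+6mr}.
\]
The left side is $\lambda^{L+12mr+o(r)}$ and the right side is $\lambda^{L+(6m+12C)r+o(r)}$. Hence $m\le2C$, a contradiction.
\end{proof}

The following inequality is known for acylindrically hyperbolic groups \cite[Theorem D]{DY26a}. It needs only superlinear divergence.

\begin{prop}\label{prop:cogrowth}
Suppose that $G$ is not virtually cyclic and that $\Div(r)/r\to\infty$. Let $N$ be an infinite normal subgroup, and put $\lambda_N=\limsup_n\#(N\cap B(n))^{1/n}$. Then $\lambda_N^2\cdot\lambda_S(G/N)\ge\lambda^2$.
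\end{prop}

\begin{proof}
Fix an integer $A\ge1$ and put $R=Ar$, with $r\to\infty$ as in the previous proof. Let $\bar V(R)$ be the size of the image of $B(R)$ in $G/N$. By the Cauchy--Schwarz inequality, at least $V(R)^2/\bar V(R)$ pairs $(z,z')\in B(R)^2$ satisfy $zN=z'N$.

To each such pair, Proposition~\ref{prop:normal} assigns an element $(z')^{-1}\sigma z$ of $N\cap B(2R+6r)$. Given this element, there are at most $(2R+6r+1)V(2r)$ possibilities for $z'$ and $V(6r)$ for $\sigma$. These determine $z$. Letting $r\to\infty$, we get
\[
\lambda_N^{2A+6}\ge\lambda^{2A-8}\,\lambda_S(G/N)^{-A}.
\]
Now take $A$-th roots and let $A\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:QI}, the hypothesis holds in the Cayley graph for $S$. Corollary~\ref{cor:poly} gives $\lambda>1$ and (1). Item (2) follows from (1), Proposition~\ref{prop:weakDiv} and Theorem~\ref{thm:tight}. Item (3) follows from (2) and Proposition~\ref{prop:cogrowth}.
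\end{proof}

\section{Non-genericity of Morse elements}\label{sec:counter}

We work with quotients of the free group $\Gamma_0=F(a,t)$, each generated by $S=\{a^{\pm1},t^{\pm1}\}$. In such a quotient, define the \emph{height} of an element by $\hgt(g)=d(g,\langle t\rangle)$. Put
\[
\omega(k)=\frac1{(k+1)\log_2(k+2)}\qquad(k\in\Z_{\ge0}).
\]
This function is decreasing and $\omega(0)=1$. Comparison with an integral gives
\begin{equation}\label{eqn:omega}
\sum_{k=h}^{h'-1}\omega(k)\ge(\log2)\big(\log\log(h'+2)-\log\log(h+2)\big).
\end{equation}
The \emph{weight} of an edge is $\omega(k)$, where $k$ is the smaller height of its endpoints. The weight $\wt(\alpha)$ of a path $\alpha$ is the sum of the weights of its edges.

\begin{dfn}
A quotient $\Gamma$ of $\Gamma_0$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $\Gamma$ is hyperbolic, $\langle t\rangle$ is infinite and malnormal, and $a\notin\langle t\rangle$;
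\item[(A2)] for each $n\in\Z$, every path from $1$ to $t^n$ has weight at least $|n|$.
\end{enumerate}
\end{dfn}

The free group $\Gamma_0$ is admissible, because a path from $1$ to $t^n$ must cross $|n|$ edges of the axis of $t$. The next proposition shows that (A2) survives a long Dehn filling with no loss in the constant.

\begin{prop}\label{prop:step}
Let $\Gamma$ be admissible, and let $g\in\Gamma$ have infinite order and not be conjugate into $\langle t\rangle$. Then $\Gamma$ has an admissible quotient in which $g$ has finite order.
\end{prop}

\begin{proof}
Let $A\ge1$ be the constant that Lemma~\ref{lem:filling} provides for $\Gamma$ and $g$.

A path of length $\ell$ through a vertex of height $h$ continues for at least $\ell/2$ steps in one direction. So its weight is at least $\sum_{0\le j<\ell/2}\omega(h+j)$. By \eqref{eqn:omega}, we can choose an integer $h_0\ge1$ such that this sum is at least $4A$ whenever $h_0\le h\le A\log_2(\ell+2)$. Next choose an integer $h_1>h_0$ such that
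\begin{equation}\label{eqn:h1}
\sum_{k=h_0}^{h_1-1}\omega(k)\ge2(2h_0+2Ah_0+A).
\end{equation}
Let $\bar\Gamma$ and $p:\bar\Gamma\to\Z$ be given by Lemma~\ref{lem:filling} for the finite set $F=B((2A+2)h_1)$.

\emph{Step 1: the quotient map is injective and preserves heights on $\{\hgt\le h_1\}$.} Suppose that $t^bu$ and $t^cv$ have the same image, where $|u|,|v|\le h_1$. Since $p$ is $A$-Lipschitz and $p(t^n)=n$, we have $|b-c|\le2Ah_1$. So $v^{-1}t^{b-c}u$ lies in $F$ and in the kernel, and is trivial. This proves injectivity. The quotient map sends $\{\hgt\le k\}$ onto $\{\hgt\le k\}$ for every $k$, so it also preserves heights up to $h_1$.

In particular, $a\notin\langle t\rangle$ in $\bar\Gamma$. Together with Lemma~\ref{lem:filling}, this gives (A1).

\emph{Step 2: along a path $\beta$ in $\bar\Gamma$ that stays at height at least $h_0$, the function $p$ changes by at most $\wt(\beta)/2+A$.} Cut $\beta$ successively, each time at the first vertex where $p$ differs by more than $A$ from its value at the previous cut. On each complete piece, $p$ changes by at most $2A$. By Lemma~\ref{lem:filling}(4) and the choice of $h_0$, each complete piece has weight at least $4A$. On the remaining piece, $p$ changes by at most $A$.

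\emph{Step 3: (A2) holds in $\bar\Gamma$.} Let $\alpha$ be a path from $1$ to $t^n$. Consider a maximal subpath $\beta$ that stays at height at least $h_0$, and suppose that it reaches height $h_1$. Its endpoints have height $h_0$, and its weight is at least the sum in \eqref{eqn:h1}.

Let $t^b$ and $t^c$ be closest points of $\langle t\rangle$ to the two endpoints. By Step 2,
\[
|b-c|\le2Ah_0+A+\wt(\beta)/2.
\]
Replace $\beta$ by the path that descends to $t^b$, follows the axis to $t^c$, and ascends again. The new path has weight at most $2h_0+|b-c|$, which is at most $\wt(\beta)$ by \eqref{eqn:h1}.

After doing this for every such $\beta$, we have a path from $1$ to $t^n$ that stays below height $h_1$ and has weight at most $\wt(\alpha)$. Read its label in $\Gamma$, starting at $1$. By Step 1 and induction along the path, this lift has the same heights and ends at $t^n$. Property (A2) for $\Gamma$ now gives $\wt(\alpha)\ge|n|$.
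\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Enumerate $\Gamma_0=\{g_0,g_1,\dots\}$. If $g_k$ has finite order in $\Gamma_k$ or is conjugate into $\langle t\rangle$ there, put $\Gamma_{k+1}=\Gamma_k$. Otherwise obtain $\Gamma_{k+1}$ from Proposition~\ref{prop:step}. Let $G$ be the direct limit. Every element of $G$ has finite order or is conjugate into $\langle t\rangle$.

A word that represents $t^n$ in $G$ does so in some $\Gamma_k$. Heights can only decrease under a quotient, so weights can only increase. Hence (A2) holds in $G$. Since weights of edges are at most $1$, we have $|t^n|=|n|$.

Every relation of $G$ holds in some $\Gamma_k$. So $\langle t\rangle$ is malnormal in $G$ and $a\notin\langle t\rangle$. It follows that $\langle t\rangle$ has infinite index, and $G$ is not virtually cyclic.

Define
\[
P(g):=\inf\{n+\wt(\alpha): n\in\Z,\ \alpha\text{ is a path from }t^n\text{ to }g\}.
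\]
Weights are invariant under left multiplication by $t$. Together with (A2), this shows that $P$ is finite and that
\[
P(t^n)=n,\qquad P(t^ng)=P(g)+n,\qquad |P(g)-P(g')|\le\wt(\alpha)
\]
for every path $\alpha$ from $g$ to $g'$. Suppose that $\hgt(g)=h$ and $d(g,g')\le1+h/2$. Then $[g,g']$ stays at height at least $h/2-1$, so its weight is at most $(1+h/2)/\max(1,h/2)\le2$. Thus $t$ is weakly contracting, with $K=2$.

Now let $S'$ be any finite symmetric generating set, and use its word metric for lengths and heights. By Theorem~\ref{thm:main}, $\lambda:=\lambda_{S'}(G)>1$. The two word metrics are bi-Lipschitz equivalent and $k\omega(k)\to0$. So there is a nonincreasing function $\eta$ with $k\eta(k)\to0$ such that
\[
|P(g)-P(gs)|\le\eta(\hgt(g))\qquad(g\in G,\ s\in S').
\]

Let $g\in B_{S'}(n)$ have infinite order. Write $g=u^{-1}t^ku$ with $k\ne0$, where $u$ is shortest in its coset $\langle t\rangle u$. The geodesic $u[1,g]$ joins $u$ to $t^ku$, and both endpoints have height $|u|$. Let $h$ be its least height. Since $P$ changes by $k$ along this geodesic, we have
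\[
1\le|k|\le n\,\eta(h).
\]
Hence $|k|=O(n)$ and $h=o(n)$, uniformly in $g$. The geodesic descends from height $|u|$ to height $h$ and returns, so $2(|u|-h)\le n$. Thus $|u|\le n/2+o(n)$.

The number of such $g$ is therefore at most $O(n)\cdot\#B_{S'}(n/2+o(n))=\lambda^{n/2+o(n)}$. Dividing by $\#B_{S'}(n)\ge\lambda^n$ finishes the proof.
\end{proof}

\section{Groups covered by the theory}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:CAT0}]
The axis of a rank-one isometry of a proper CAT(0) space is strongly contracting \cite[Theorem 5.4]{BF09}. The parameter of the nearest point projection then satisfies Definition~\ref{dfn:weak}. In a hierarchically hyperbolic group, Morse quasi-geodesics are weakly contracting \cite{ABD21}; see also \cite[Proposition 7.5]{Cho25a}. In both cases, Lemma~\ref{lem:QI} and Theorem~\ref{thm:main} apply.
\end{proof}

The same argument covers groups quasi-isometric to any geodesic space with a strongly contracting geodesic ray. Mapping class groups are covered because pseudo-Anosov axes are weakly contracting \cite{Beh06,DR09}.

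A superlinear-divergent quasi-geodesic in the sense of \cite{GS21,CCHR} is also weakly contracting. Indeed, for large $h$, a path of length at most $1+h/2$ that starts at distance $h$ from it is too short to have a large projection.

Finally, the proof of Theorem~\ref{thm:main} uses only the two inequalities of Proposition~\ref{prop:weakDiv}. Its conclusions therefore also hold whenever $G$ is not virtually cyclic and $\Div(r)\ge e^{cr}$ for some $c>0$ and all large $r$.

\appendix

\section{Facts about Dehn fillings}\label{app:filling}

We prove the lemma used in Section~\ref{sec:counter}. Its point is that $A$ does not depend on $F$.

\begin{lem}\label{lem:filling}
Let $\Gamma$ be a hyperbolic group with a finite symmetric generating set $S$. Let $\langle t\rangle$ be an infinite malnormal subgroup, and let $g$ be an element of infinite order that is not conjugate into $\langle t\rangle$. Then there is $A\ge1$ such that, for every finite $F\subseteq\Gamma$, there are a quotient $\bar\Gamma$ and a function $p:\bar\Gamma\to\Z$ with the following properties.
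\begin{enumerate}
\item The quotient map is injective on $F$, and $g$ has finite order in $\bar\Gamma$.
\item $\bar\Gamma$ is hyperbolic, and $\langle t\rangle$ is infinite and malnormal in $\bar\Gamma$.
\item $p(t^n)=n$ for all $n$, and $p$ is $A$-Lipschitz for the word metric of $S$.
\item If a path of length $\ell$ joins $u$ to $v$ and $|p(u)-p(v)|>A$, then it has a vertex within $A\log_2(\ell+2)$ of $\langle t\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be the maximal virtually cyclic subgroup containing $g$. By malnormality, no nontrivial power of $g$ is conjugate into $\langle t\rangle$. So $\{\langle t\rangle,E\}$ is an almost malnormal collection of quasiconvex subgroups. By \cite[Theorem 7.11]{Bow12}, $\Gamma$ is hyperbolic relative to this collection, and also relative to $E$ alone.

Choose $k\ge1$ such that $\langle g^k\rangle$ is normal in $E$. Let $N_i$ be the normal closure of $g^{ki}$ in $\Gamma$, and put $\Gamma_i=\Gamma/N_i$. The Dehn filling theorem \cite[Theorem 1.1]{Osi07} states the following for all large $i$. The quotient map is injective on any prescribed finite set, the groups $\langle t\rangle$ and $E/\langle g^{ki}\rangle$ embed in $\Gamma_i$, and $\Gamma_i$ is hyperbolic relative to them. Peripheral subgroups are almost malnormal, and a group that is hyperbolic relative to hyperbolic subgroups is hyperbolic. This gives (1) and (2).

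Enlarge $S$ by generators of $E$. Let $X$ be the cusped space of $(\Gamma,E)$ \cite{GM08}, obtained by attaching combinatorial horoballs to the cosets of $E$ in the Cayley graph. It is a locally finite hyperbolic graph. The cusped space $X_i$ of the filling is $N_i\backslash X$, up to loops and multiple edges. We use three facts, valid for all large $i$.
\begin{enumerate}
\item[(a)] There is an integer $\delta$, independent of $i$, such that each vertex on a side of a geodesic triangle in $X_i$ is within $\delta$ of a vertex on another side. This is \cite[Proposition 2.3]{AGM09}. That paper assumes torsion-freeness, but the proof of this proposition does not use it. It combines the uniform relative isoperimetric inequality of \cite[Lemma 5.3]{Osi07} with \cite[Theorem 3.24]{GM08}.
\item[(b)] Any two elements of $\Gamma_i$ are joined by a \emph{regular} geodesic of $X_i$. This means that each excursion into a horoball consists of two vertical segments and a horizontal segment of length at most $3$ \cite[Lemma 3.10]{GM08}. On such a geodesic, a vertex of depth at most $D$ is within $D+3$ of a vertex of the geodesic that belongs to $\Gamma_i$.
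\item[(c)] There is a function $\varphi$, independent of $i$, such that elements of $\Gamma_i$ at distance at most $D$ in $X_i$ are at word distance at most $\varphi(D)$ for $S$. This holds because $X$ is locally finite and paths in $X_i$ lift to $X$.
\end{enumerate}

The element $t$ is loxodromic on $X$, since it has infinite order and is not conjugate into $E$. For any fixed $L$ and all large $i$, we have $d_{X_i}(1,t^n)=d_X(1,t^n)$ for $|n|\le L$, because $N_i\setminus\{1\}$ eventually misses each finite set. By (a) and the local-to-global principle for quasi-geodesics \cite[Chapter 3, Theorem 1.4]{CDP90}, $n\mapsto t^n$ is a quasi-geodesic in $X_i$ with constants independent of $i$.

Let $p(u)$ be an integer $n$ minimizing $d_{X_i}(u,t^n)$. The standard properties of nearest point projections in hyperbolic spaces give (3), with a constant independent of $i$. They also give $\theta$, independent of $i$, such that if $|p(u)-p(v)|>\theta$, then every geodesic of $X_i$ from $u$ to $v$ has a vertex within $\theta$ of $\langle t\rangle$.

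Let $\alpha$ be a path of length $\ell$ in the Cayley graph joining such $u$ and $v$. By (b) and (c), a regular geodesic from $u$ to $v$ contains some $w\in\Gamma_i$ at word distance at most $\varphi(2\theta+3)$ from $\langle t\rangle$.

Cut $\alpha$ at a middle vertex, and join the endpoints of each half by a regular geodesic. By (a) and (b), one of these two geodesics contains some $w'\in\Gamma_i$ with $d_{X_i}(w,w')\le2\delta+3$. Repeat this with $w'$ and the corresponding half. After at most $\lceil\log_2\ell\rceil$ steps we reach a vertex of $\alpha$. By (c), its word distance from $\langle t\rangle$ is at most
\[
\varphi(2\theta+3)+\lceil\log_2\ell\rceil\,\varphi(2\delta+3).
\]
This gives (4) for some $A$ independent of $i$. We take $\bar\Gamma=\Gamma_i$ with $i$ large in terms of $F$.
\end{proof}

\end{document}
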